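\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\hm}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Scal}{\operatorname{Scal}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tg}{\tilde g}
\newcommand{\tG}{\tilde G}
\newcommand{\cur}[1]{[\![#1]\!]}

\begin{document}

\title[Weak convergence and scalar curvature]{Weak convergence without cancellation under a lower bound on scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a compactness theorem for closed oriented three-manifolds of unit volume with a lower bound on scalar curvature and upper bounds on the Sobolev constant and the first Betti number. None of the bounds needs to be small. After the removal of sets of vanishing volume and boundary area, a subsequence converges as integral currents in Hilbert space, without cancellation, to a countably $\hm^3$-rectifiable cycle of multiplicity one. This cycle carries a measurable Riemannian metric, and the volume measures, metric tensors, eigenvalues and eigenfunctions converge to those of the limit. As an application, we show that Weyl's law holds uniformly on this class of manifolds.
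\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

Noncollapsing manifolds with a lower bound on Ricci curvature form a precompact family, and their limits are rectifiable. In this article we prove a theorem of this kind in dimension three, with a lower bound on scalar curvature only.

For Ricci curvature, rectifiability of the limit and convergence of the spectrum are due to Cheeger--Colding \cite{CC}. Sormani--Wenger \cite[Theorem 7.1]{SW} recovered rectifiability in nonnegative Ricci curvature by showing that the fundamental cycles converge as integral currents without cancellation. They also showed that cancellation does occur under positive scalar curvature \cite[Example 7.2]{SW}. Since then, a main goal of the subject has been a compactness theorem for scalar curvature in which volume is preserved and the limit is a rectifiable, infinitesimally Euclidean space; see the conjectures of Gromov and Sormani in \cite{Gr,So}.

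Two phenomena stand in the way. The first is the presence of many small tunnels, as in the example just mentioned. We exclude it by bounding the first Betti number. The second is that distances can be shortened along sets of tiny volume. This was discovered by Lee--Naber--Neumayer \cite{LNN} and, in dimension three, by Kazaras--Xu \cite{KX}, and it occurs even among uniformly biLipschitz metrics. We therefore replace isometric embeddings by maps adapted to the Dirichlet energy. Noncollapsing is expressed by a Sobolev inequality.

\begin{defn}
For $\Lambda\geq1$, let $\cM(\Lambda)$ be the class of closed, connected, oriented Riemannian $3$-manifolds $M$ of volume $1$ such that $\Scal\geq-\Lambda$, $b_1(M)\leq\Lambda$, and
\begin{equation}\label{sob}
\|h\|_{L^6}^2\leq\Lambda\int_M|\nabla h|^2\quad\text{for all smooth $h$ with $\textstyle\int_M h=0$.}
\end{equation}
\end{defn}

Our limit spaces lie in the Hilbert space $\ell^2$. We use currents in the sense of Ambrosio--Kirchheim \cite{AK}.

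\begin{defn}
A Riemannian cycle $(X,g)$ consists of an oriented countably $\hm^3$-rectifiable set $X\subset\ell^2$ of finite measure, whose current $\cur X$ of multiplicity one has no boundary, and a measurable field $g$ of inner products on the approximate tangent spaces of $X$.
\end{defn}

A \emph{cylinder function} on $\ell^2$ is a smooth function $F$ of finitely many coordinates. A Riemannian cycle has a volume measure $\vol_g$ and an energy $\int|dF|_g^2\,d\vol_g$.

Suppose that $\Phi_n$ maps $M_n$ to a compact set $Z$ and that $\Phi_{n\#}\vol\to\mu$ weakly. Functions $h_n$ on $M_n$ \emph{converge in measure} to a function $h$ on $Z$ if for each $\varepsilon>0$ there is a continuous $F$ such that $\mu\{|h-F|>\varepsilon\}<\varepsilon$ and $\vol\{|h_n-F\circ\Phi_n|>\varepsilon\}<\varepsilon$ for large $n$.

Our main result is the following.

\begin{thm}\label{main}
For every sequence $(M_n)$ in $\cM(\Lambda)$ there exist a subsequence, a compact set $Z\subset\ell^2$, smooth maps $\Phi_n:M_n\to Z$, and a Riemannian cycle $(X,g)$ in $Z$ with the following properties.
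\begin{enumerate}
\item[(i)] The measures $\Phi_{n\#}\vol$ converge weakly to $\vol_g$.
\item[(ii)] For every cylinder function $F$, the functions $|\nabla(F\circ\Phi_n)|^2$ converge in measure to $|dF|_g^2$, and their integrals converge to the energy of $F$.
\item[(iii)] There are open sets $M_n'\subset M_n$ with $\vol(M_n\setminus M_n')\to0$ and $\operatorname{Area}(\partial M_n')\to0$ such that $\Phi_{n\#}\cur{M_n'}$ is a bounded sequence of integral currents converging weakly to $\cur X$. Their masses converge to the mass of $\cur X$.
\item[(iv)] The energy of $(X,g)$ is closable, and the associated Laplacian has discrete spectrum. For every $j$ we have $\lambda_j(M_n)\to\lambda_j(X)$, and orthonormal eigenfunctions of $M_n$ converge in measure to an orthonormal basis of eigenfunctions of $X$.
\end{enumerate}
\end{thm}

The maps $\Phi_n$ are built from Green's functions and involve choices. By (iv), the measure space $X$ with its energy is nevertheless the spectral limit of the subsequence. It is connected in the sense that $\lambda_1(X)\geq1/\Lambda$. Precompactness in the spectral sense follows from \eqref{sob} alone, by Kasue--Kumura \cite{KK}. The content of Theorem~\ref{main} is that the limit is a three-dimensional rectifiable cycle, and that its measure and its energy come from one and the same Riemannian metric.

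The theorem has a consequence in which no limit space appears. Let $p_t$ denote the heat kernel.

\begin{thm}\label{weyl}
For all $\Lambda\geq1$ and $\varepsilon>0$ there is $t_0>0$ such that every $M\in\cM(\Lambda)$ satisfies
\[
\int_M\big|(4\pi t)^{3/2}p_t(x,x)-1\big|\,dx\leq\varepsilon
\quad\text{and}\quad
\Big|\frac{6\pi^2\,\#\{j:\lambda_j(M)\leq\lambda\}}{\lambda^{3/2}}-1\Big|\leq\varepsilon
\]
for all $0<t\leq t_0$ and $\lambda\geq1/t_0$.
\end{thm}

Section~\ref{sec:ex} shows that none of the three bounds defining $\cM(\Lambda)$ can be omitted here. We record two geometric special cases.

\begin{cor}\label{geom}
Fix a closed, connected, oriented $3$-manifold $M$ and $c>0$. Theorems~\ref{main} and~\ref{weyl} apply to each of the following families of unit volume metrics on $M$:
\begin{enumerate}
\item[(a)] the metrics with $\Scal\geq-1/c$ such that $\operatorname{Area}(\partial U)\geq c\vol(U)^{2/3}$ for all smooth domains $U$ of volume at most $1/2$;
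\item[(b)] the Yamabe minimizers with Yamabe constant at least $c$.
\end{enumerate}
\end{cor}

The closest earlier result is the compactness theorem of Lee--Naber--Neumayer \cite{LNN}. In every dimension, it gives convergence in the $d_p$ sense to a rectifiable Riemannian space, provided that the scalar curvature is almost nonnegative and the entropy is almost Euclidean. This smallness is what allows them to use Ricci flow. In dimension three, harmonic functions have been used to prove stability of rigidity theorems, where the limit is known beforehand; see Dong--Song \cite{DS}, Allen--Bryden--Kazaras \cite{ABK} and Bryden--Chen \cite{BC}. The excision in (iii) is modeled on \cite{DS}. Mazurowski--Yao \cite{MY1,MY2} study whether scalar curvature bounds pass to weak limits that are assumed to be smooth. Convergence of Yamabe metrics under additional integral curvature bounds was studied by Akutagawa \cite{Ak}.

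Theorem~\ref{main} differs from the conjectures in \cite{So} in three respects. Its noncollapsing hypothesis is different, it makes no assertion about Riemannian distances, and we do not prove a synthetic scalar curvature bound on $X$.

The proof rests on a Hessian estimate for quotients of resolvent kernels, established in Section~\ref{sec:green} after the preliminaries of Section~\ref{sec:pre}. In Section~\ref{sec:limit} it yields strong convergence of the metric tensors. In Section~\ref{sec:rank} we show that none of the three tangent directions is lost in the limit. Section~\ref{sec:proof} contains the proofs of the results above. There, following the idea of \cite{SW}, we obtain rectifiability from the closure theorem for integral currents, and we then show that the multiplicity is one.

\section{Preliminaries}\label{sec:pre}

In Sections~\ref{sec:pre} and~\ref{sec:green}, $(M,g)\in\cM(\Lambda)$ is fixed, and $C,c$ denote positive constants depending only on $\Lambda$.

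\subsection{Heat kernel and resolvent}
Let $\varphi_0=1,\varphi_1,\dots$ be orthonormal eigenfunctions of $-\Delta$ with eigenvalues $0=\lambda_0<\lambda_1\leq\dots$. By the theorem of Nash and Varopoulos \cite[Chapter 4]{SC}, \eqref{sob} implies
\begin{equation}\label{heat}
p_t(x,y)\leq C(1+t^{-3/2}).
\end{equation}
Hence $\#\{j:\lambda_j\leq\lambda\}\leq C(1+\lambda)^{3/2}$ and $|\varphi_j|\leq C(1+\lambda_j)^{3/4}$. Since $\lambda_1\geq1/\Lambda$, we also have $|p_t-1|\leq Ce^{-t/\Lambda}$ for $t\geq1$.

The resolvent kernel $G_x=\int_0^\infty e^{-s}p_s(x,\cdot)\,ds$ solves $(1-\Delta)G_x=\delta_x$ and satisfies
\begin{equation}\label{res}
G_x\geq c,\qquad\int_MG_x=1,\qquad\int_M|\nabla\log G_x|^2=1,\qquad\vol\{G_x>t\}\leq Ct^{-3}.
\end{equation}
For the third property, integrate $\Delta\log G_x=1-|\nabla\log G_x|^2$. For the fourth we may assume that $t$ is large. The integral over $s>C/t^2$ is then at most $t/2$, and the remaining part has $L^1$-norm at most $C/t^2$.

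On any manifold, the spectral theorem gives
\begin{equation}\label{poin}
\iint|h(x)-h(y)|^2p_t(x,y)\leq2t\int|\nabla h|^2
\end{equation}
for compactly supported Lipschitz functions $h$.

\begin{lem}\label{tail}
If $|h|\leq A$ and $\|\Delta h\|_{6/5}\leq A$, then $\sum_{\lambda_j>\lambda}\lambda_j\langle h,\varphi_j\rangle^2\leq CA^2\lambda^{-1/6}$.
\end{lem}

\begin{proof}
Put $k=h-e^{\Delta/\lambda}h$. The sum is at most $-2\int k\Delta h\leq2A\|k\|_6$. Now interpolate between $|k|\leq2A$ and $\|k\|_2^2\leq\lambda^{-1}\|\nabla h\|_2^2\leq\lambda^{-1}A^2$.
\end{proof}

\subsection{Conformal blow-up}
We use a variant of the stereographic projection in \cite{Sch}. Fix $o\in M$ and set
\[
\gamma=G_o,\qquad\tg=\gamma^4g,\qquad N=(M\setminus\{o\},\tg).
\]
Then $\Scal_{\tg}=\gamma^{-4}(\Scal_g-8)$. \emph{In an integral over $N$, all norms, derivatives and measures refer to $\tg$. In an integral over $M$ they refer to $g$.} The measure $|\nabla h|^3\,d\vol$ is the same for both metrics. Since $\gamma\geq c$, volumes and Dirichlet integrals on $M$ are at most $C$ times those on $N$.

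For compactly supported $h$ we have $\int_N|\nabla h|^2=\int_M(|\nabla(\gamma h)|^2+(\gamma h)^2)$. Hence $\|h\|_{L^6(N)}^2\leq C\int_N|\nabla h|^2$, and the heat kernel $\tilde p_s$ of $N$ is at most $Cs^{-3/2}$ for all $s>0$. The minimal Green's function of $N$ is
\[
\tG_x=\int_0^\infty\tilde p_s(x,\cdot)\,ds=\frac{G_x}{\gamma(x)\gamma}.
\]
If $\tG_x(y)>t$, then $\int_0^{C/t^2}\tilde p_s(x,y)\,ds\geq t/2$. Together with \eqref{poin}, this gives
\begin{equation}\label{green}
\int_N1_{\{\tG_x>t\}}\leq Ct^{-3},\qquad
\int_N\int_N1_{\{\tG_x(y)>t\}}|h(x)-h(y)|^2\leq Ct^{-5}\int_N|\nabla h|^2.
\end{equation}

\subsection{Convergence in measure}
Convergence in measure, written $h_n\to h$, is preserved by continuous operations. It implies convergence of integrals when the $h_n$ are uniformly integrable. A sequence converges if it can be approximated in measure arbitrarily well, for large $n$, by convergent sequences.

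\begin{lem}\label{sets}
Let $h_n\to h$ be vector valued, and let $h$ be continuous on a compact set $E\subset Z$. Then there are Borel sets $E_n\subset M_n$ with $1_{E_n}\to1_E$ and with the following property. If $y_n\in E_n$ and $\Phi_n(y_n)\to z$ along a subsequence, then $z\in E$ and $h_n(y_n)\to h(z)$.
\end{lem}

\begin{proof}
Extend $h|_E$ to a continuous map $F$ on $Z$. Put $E_n=\{d(\Phi_n,E)+|h_n-F\circ\Phi_n|<\delta_n\}$, where $\delta_n\to0$ sufficiently slowly.
\end{proof}

\subsection{Integral currents in Hilbert space}\label{sec:cur}
A sequence of integral currents is \emph{bounded} if their masses and the masses of their boundaries are bounded. In a compact metric space, a bounded sequence has a subsequence converging weakly to an integral current \cite[Theorems 5.2 and 8.5]{AK}.

Let $z_i$ be the coordinates of $\ell^2$. By \cite[Theorems 4.5 and 9.5]{AK}, an integral $3$-current $T$ in $\ell^2$ is given by a countably $\hm^3$-rectifiable set $X$, a unit $3$-vector field $\tau$ orienting $X$, and a positive integer multiplicity $\theta$. That is,
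\begin{equation}\label{rep}
T(F,z_i,z_k,z_l)=\int_XF\,\theta\,\tau^{ikl}\,d\hm^3,\qquad\mathbf M(T)=\int_X\theta\,d\hm^3.
\end{equation}

\section{A Hessian estimate for Green's functions}\label{sec:green}

Let $x\in N$ and $f=\tG_x$. Up to the end of the proof of Theorem~\ref{hess} we work in the metric $\tg$. The function $f:N\setminus\{x\}\to(0,\infty)$ is harmonic and proper, with flux $\int_{\{f=t\}}|\nabla f|=1$. For an open set $U$, put
\[
w_U(t)=\int_{U\cap\{f=t\}}|\nabla f|^2.
\]
Call an open interval $I$ \emph{simple} if, for each component $U$ of $f^{-1}(I)$, all regular level sets of $f|_U$ are connected. The Hessian of a function vanishes almost everywhere on its critical set, and we read $0/0$ as $0$.

\begin{thm}\label{hess}
We have $w_N(t)\leq Ct^2$ for almost every $t$. For every $t>0$,
\begin{equation}\label{band}
\int_{\{t<f<2t\}}|\nabla f|^3\leq Ct^3,\qquad\int_{\{t<f<2t\}}\frac{|\nabla^2f|^2}{|\nabla f|}\leq Ct.
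\end{equation}
If $(t_1,t_2)$ is simple and $U$ is a component of $f^{-1}(t_1,t_2)$, then for almost every $t\in(t_1,t_2)$
\begin{equation}\label{sharp}
t^{-2}w_U(t)\leq4\pi+C\big(t_1/t+t/t_2+t_1^{-3/2}\big).
\end{equation}
\end{thm}

For nonnegative scalar curvature and connected level sets, the bound $w_N\leq4\pi t^2$ is due to Munteanu--Wang \cite{MW}; see also \cite{AMO,CL}. We adapt their argument. The point here is that the negative part of $\Scal_{\tg}$ produces only an error controlled by \eqref{res}.

\begin{lem}\label{top}
Every regular level set of $f$ has at most $b_1(M)+1$ components. Among any $2b_1(M)+1$ open intervals with disjoint compact closures in $(0,\infty)$, at least one is simple.
\end{lem}

\begin{proof}
Cut $M$ along finitely many regular levels. The dual graph has first Betti number at most $b_1(M)$. By the maximum principle, there is exactly one piece above the highest level and exactly one below the lowest, and all other pieces have degree at least two. With a single level this gives the first claim. In general, summing $\deg-2$ over the vertices shows that at most $2b_1(M)$ of them have degree three or more.

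Subintervals of simple intervals are simple, so we may enlarge the given intervals until their endpoints are regular values. Cut at the endpoints. In each interval that is not simple, cut also at a level which shows this. Each such interval then contains a vertex of degree at least three.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{hess}]
We treat two cases together. In the first, $U=N$, $(t_1,t_2)=(0,\infty)$ and $\beta=b_1(M)+1$. In the second, $U$ is as in \eqref{sharp} and $\beta=1$. In both cases the regular levels of $f|_U$ have Euler characteristic at most $2\beta$. Write $w=w_U$, and let $\sigma(t)$ be the $g$-area of $U\cap\{f=t\}$. By the coarea formula and \eqref{res},
\begin{equation}\label{sigma}
\Sigma:=\int_{t_1}^{t_2}\sigma(t)\frac{dt}t=\int_M1_U|\nabla\log G_x-\nabla\log\gamma|\leq2\vol_g(U)^{1/2}.
\end{equation}

Stern's inequality \cite{St}, in the form of \cite[Proposition 4.2]{BKKS}, states the following. If $s<s'$ are regular values and $V=U\cap\{s<f<s'\}$, then
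\[
\frac12\int_V\Big(\frac{|\nabla^2f|^2}{|\nabla f|}+\Scal_{\tg}|\nabla f|\Big)\leq\int_{\partial V}\partial_{\mathbf n}|\nabla f|+2\pi\int_s^{s'}e(t)\,dt,
\]
where $\mathbf n$ is the outer normal and $e(t)$ is the Euler characteristic of the level set. Note that
\[
\Scal_{\tg}|\nabla f|_{\tg}\,d\vol_{\tg}=(\Scal_g-8)|\nabla f|_g\,d\vol_g.
\]
Let $0\leq\chi\in C_c^\infty(t_1,t_2)$. We apply the inequality to the superlevel sets of $\chi$ and integrate. The boundary terms add up to $-\int_U\langle\nabla\chi(f),\nabla|\nabla f|\rangle=\int\chi''w\,dt$, so
\begin{equation}\label{stern}
\frac12\int_U\chi(f)\frac{|\nabla^2f|^2}{|\nabla f|}\leq\int\chi''w\,dt+\int\chi\,(4\pi\beta+C_0\sigma)\,dt,\qquad C_0=\tfrac12(\Lambda+8).
\end{equation}

Let $q$ be the second derivative of $f$ in the unit direction of $\nabla f$. As $\nabla^2f$ is trace free, $|\nabla^2f|^2\geq\frac32q^2$. Expanding $(q-2|\nabla f|^2/f)^2\geq0$, we get
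\[
\frac{|\nabla^2f|^2}{2|\nabla f|}\geq\frac3f\langle\nabla|\nabla f|,\nabla f\rangle-\frac3{f^2}|\nabla f|^3.
\]
Insert this in \eqref{stern} and integrate by parts. In the sense of distributions,
\[
w''-3w'/t+3w/t^2\geq-4\pi\beta-C_0\sigma.
\]
Consequently, the function
\[
y(t)=\frac{w(t)}t-4\pi\beta t-\frac{C_0}2\int_{t_1}^{t_2}\min(t^2,s^2)\frac{\sigma(s)}{s^2}\,ds
\]
satisfies $ty''-y'\geq0$, which means that it is a convex function of $t^2$. Since $y\leq w/t$ and $\min(t^2,s^2)\leq ts$, for almost all $s_1<t<s_2$ we obtain
\begin{equation}\label{three}
\frac{w(t)}{t^2}\leq4\pi\beta+C_0\Sigma+\frac{s_1}t\,\frac{w(s_1)}{s_1^2}+\frac t{s_2}\,\frac{w(s_2)}{s_2^2}.
\end{equation}

Consider the first case. The integral $\int_{\{s<f<2s\}}|\nabla\log f|^3$ is conformally invariant. By the usual asymptotics of $G_x$ at $x$ and of $\gamma$ at $o$, it stays bounded as $s\to0$ and as $s\to\infty$. We may therefore let $s_1\to0$ and $s_2\to\infty$ along sequences on which $w(s)/s^2$ is bounded. This gives $w_N\leq Ct^2$, and hence the first part of \eqref{band}. The second part follows from \eqref{stern} and \eqref{sigma}, with $\chi$ a bump function adapted to $[t,2t]$.

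In the second case, $w\leq w_N\leq Ct^2$, and $\vol_g(U)\leq Ct_1^{-3}$ by \eqref{green}. Thus \eqref{three} gives \eqref{sharp}.
\end{proof}

A \emph{profile} is a function $\chi$ on $[0,\infty)$ with $\chi(0)=0$ and $0\leq\chi'\in C_c^\infty(0,\infty)$. A \emph{test function} with profile $\chi$ is a function $u=\chi(\tG_x)$ with $x\in N$. It is smooth on $M$ and vanishes near $o$.

\begin{cor}\label{test}
Every test function $u$ with profile $\chi$ satisfies
\[
\sup|u|+\int_N\Big(|\nabla u|^2+|\nabla u|^3+\frac{|\nabla^2u|^2}{|\nabla u|}\Big)+\int_M|\Delta u|^{6/5}\leq C(\chi,\Lambda).
\]
Moreover, $\int_M1_{\{K\leq\gamma\leq2K\}}|\nabla\log\gamma|^3\leq C$ for every $K>0$.
\end{cor}

\begin{proof}
The bounds on $N$ follow from \eqref{band} and the flux identity. Here we use $(\chi'')^2\leq C(\chi)\chi'$, which holds because $\chi'\geq0$. In the metric $g$ we have $\Delta u=\chi''(f)|\nabla f|^2-2\langle\nabla\log\gamma,\nabla u\rangle$, which is bounded in $L^{6/5}$ by \eqref{band} and \eqref{res}.

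For the last claim write $1/\gamma=\int_Mf_x\,dx$ with $f_x=G_x/\gamma$. Being a constant multiple of $\tG_x$, the function $f_x$ satisfies \eqref{band}. If $\gamma(y)\geq K$, then $\vol\{x:f_x(y)>t\}\leq C\min(1,(tK)^{-3})$ by \eqref{res}. H\"older's inequality in $x$ therefore gives
\[
\Big\|\int_M1_{\{t<f_x\leq2t\}}|\nabla f_x|\,dx\Big\|_{L^3(\{\gamma\geq K\})}\leq Ct\min\big(1,(tK)^{-2}\big).
\]
Summing over dyadic $t$, we get $\|\nabla(1/\gamma)\|_{L^3(\{\gamma\geq K\})}\leq C/K$.
\end{proof}

\begin{prop}\label{approx}
For every $\varepsilon>0$ there are a profile $\chi$ and an integer $m$, depending only on $\varepsilon$ and $\Lambda$, with the following property. If $\varphi$ is smooth and $|(1-\Delta)\varphi|\leq1$ on $M$, then there are test functions $u_1,\dots,u_m$ with profile $\chi$ and numbers $|c_i|\leq1$ such that
\[
\Big\|\varphi/\gamma-\sum c_iu_i\Big\|_{W^{1,2}(M)}\leq\varepsilon.
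\]
\end{prop}

\begin{proof}
Put $h=\gamma^{-5}(1-\Delta)\varphi$. Then $\varphi/\gamma=\int_N\tG_x\,h(x)\,dx$, with $\int_N|h|\leq1$ and $\int_Nh^2\leq C$. By the Sobolev inequality on $N$, it suffices to approximate the gradient in $L^2(N)$. Take a profile with $\chi'\leq1$ and with $\chi'=1$ on $[\delta,1/\delta]$. The flux identity gives
\begin{gather*}
\Big\|\int_N1_{\{\tG_x<\delta\}}|\nabla\tG_x||h(x)|\,dx\Big\|_{L^2(N)}\leq\sqrt\delta,\\
\Big\|\int_N1_{\{t<\tG_x\leq2t\}}|\nabla\tG_x||h(x)|\,dx\Big\|_{L^2(N)}\leq\frac Ct.
\end{gather*}
The first bound uses Minkowski's inequality, and the second uses Cauchy--Schwarz in $x$ and \eqref{green}. Summing the second over dyadic $t\geq1/\delta$, we see that $\nabla(\varphi/\gamma)$ is within $C\sqrt\delta$ of $\int_N\nabla\chi(\tG_x)h(x)\,dx$. Now replace this integral by an average over $m$ independent samples of $x$, with density proportional to $|h|$. The mean square error is at most $C(\chi,\Lambda)/m$.
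\end{proof}

\section{The limit measure and its energy}\label{sec:limit}

Let $(M_n)$ be a sequence in $\cM(\Lambda)$. Choose points $o_n$ and define $\gamma_n$ and $N_n$ as above. We pass to subsequences without changing notation. Assume that $\lambda_j(M_n)\to\lambda_j\in[0,\infty]$ for every $j$. Until further notice, only indices with $\lambda_j<\infty$ are considered.

Apply Proposition~\ref{approx} to multiples of the eigenfunctions $\varphi_{n,j}$, with $\varepsilon=1,\frac12,\frac13,\dots$, and assume that all the coefficients converge as $n\to\infty$. This produces countably many sequences $(u_n^i)_n$ of test functions, whose profiles depend only on $i$. After multiplying the profiles by constants, Corollary~\ref{test} gives
\begin{equation}\label{norm}
\sup|u_n^i|+\|\nabla u_n^i\|_{L^3}+\int_{N_n}\frac{|\nabla^2u_n^i|^2}{|\nabla u_n^i|}\leq2^{-i}.
\end{equation}
Define
\[
Z=\prod_i[-2^{-i},2^{-i}]\subset\ell^2,\qquad\Phi_n=(u_n^1,\dots,u_n^n,0,\dots),
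\]
and assume that $\Phi_{n\#}\vol\to\mu$. By construction, for every $j$ and $\varepsilon>0$ there is a linear cylinder function $L$ with
\begin{equation}\label{dense}
\limsup_n\|\varphi_{n,j}/\gamma_n-L\circ\Phi_n\|_{W^{1,2}(M_n)}\leq\varepsilon.
\end{equation}

Next, put $D_n=\sum_{i\leq n}|\nabla u_n^i|_{\tg_n}$ and $B_n=\max(\gamma_n,D_n)$. By \eqref{norm} and Cauchy--Schwarz,
\begin{equation}\label{D}
\int_{N_n}D_n^3\leq1,\qquad\int_{N_n}\frac{|\nabla D_n|^2}{D_n}\leq1,\qquad\int_{M_n}1_{\{B_n>K\}}\leq C/K.
\end{equation}
Fix a smooth $\eta:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and let
\[
a_n^K=\eta(B_n/K).
\]
On $\{B_n\leq2K\}$, with bounds depending only on $K$ and $\Lambda$, the metrics $g_n$ and $\tg_n$ are comparable, the gradients $\nabla u_n^i$ are bounded, and $\nabla B_n$ and the $\tg_n$-Hessians of the $u_n^i$ are bounded in $L^2$.

Finally, using the metric $g_n$, define
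\[
\Gamma_n^{ik}=\langle\nabla u_n^i,\nabla u_n^k\rangle,\qquad J_n^{ikl}\,d\vol=du_n^i\wedge du_n^k\wedge du_n^l.
\]

\begin{prop}\label{limit}
Along a subsequence, the following hold.
\begin{enumerate}
\item[(a)] The $\varphi_{n,j}$ converge in measure to an orthonormal basis $(\varphi_j)$ of $L^2(\mu)$. Every sequence bounded in $W^{1,2}(M_n)$ has a subsequence converging in measure.
\item[(b)] The functions $\gamma_n,B_n,\Gamma_n^{ik},J_n^{ikl}$ converge in measure to functions $\gamma,B,\Gamma^{ik},J^{ikl}$.
\item[(c)] For every cylinder function $F$,
\[
\int\sum_{i,k}\Gamma^{ik}\partial_iF\,\partial_kF\,d\mu=\lim_n\int_{M_n}|\nabla(F\circ\Phi_n)|^2=\sum_j\lambda_j\langle F,\varphi_j\rangle^2.
\]
Cylinder functions are dense in the Hilbert space $\mathbb H$ of all $h\in L^2(\mu)$ with $\sum(1+\lambda_j)\langle h,\varphi_j\rangle^2<\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{dense}, the functions $\varphi_{n,j}/\gamma_n$ converge. The case $j=0$, together with $\int_{M_n}\gamma_n=1$, shows that $\gamma_n$ converges. Hence $\varphi_{n,j}$ converges, and the limits are orthonormal by bounded convergence. A function of $W^{1,2}$-norm one is within $\lambda^{-1/2}$, in $L^2$, of its projection to the eigenvalues at most $\lambda$. There are boundedly many of these, so (a) follows.

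For fixed $K$, the products of $a_n^K$ with $B_n$, and with the $\tg_n$-versions of $\Gamma_n^{ik}$ and $J_n^{ikl}$, are bounded in $W^{1,2}(M_n)$. Thus (b) follows from (a), \eqref{D} and a diagonal argument.

The first equality in (c) holds because $\Gamma_n^{ik}$ is bounded in $L^{3/2}$. The second follows from Lemma~\ref{tail}, since $\Delta(F\circ\Phi_n)$ is bounded in $L^{6/5}$.

Let $\mathbb D$ be the closure of the cylinder functions in $\mathbb H$. By the equalities just proved, $\mathbb D$ is stable under composition with smooth functions of several variables having bounded derivatives. By \eqref{dense}, it contains $\varphi_j/\gamma$ and $1/\gamma$. It therefore contains $\varphi_j\eta(\gamma/K)$. By \eqref{res}, the functions $\varphi_{n,j}\eta(\gamma_n/K)$ are bounded in $W^{1,2}$ independently of $n$ and $K$. So $\varphi_j\eta(\gamma/K)$ is bounded in $\mathbb H$, and it converges weakly to $\varphi_j$ as $K\to\infty$. Thus $\varphi_j\in\mathbb D$.
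\end{proof}

We will use the next lemma in place of the Lebesgue differentiation theorem.

\begin{lem}\label{leb}
Let $h_n\to h$ in measure and let $r_n\to0$.
\begin{enumerate}
\item[(a)] If the $h_n$ are uniformly integrable, then $\int_{M_n}\int_{M_n}|h_n(x)-h_n(y)|\,p_{sr_n^2}(x,y)\to0$, uniformly for bounded $s$.
\item[(b)] If the $h_n$ are uniformly bounded and vanish outside $\{B_n\leq K\}$, then for every $t>0$
\[
r_n^{-3}\int_{N_n}\int_{N_n}1_{\{r_n\tG_x(y)>t\}}|h_n(x)-h_n(y)|^2\to0.
\]
\end{enumerate}
\end{lem}

\begin{proof}
The two expressions are at most $2\|h_n\|_{L^1(M_n)}$ and $Ct^{-3}\|h_n\|^2_{L^2(N_n)}$, respectively. By approximation we may therefore take $h_n=F\circ\Phi_n$ in (a) and $h_n=a_n^K\,F\circ\Phi_n$ in (b), with $F$ a cylinder function. Then \eqref{poin} and \eqref{green} apply.
\end{proof}

\section{The rank of the limit metric}\label{sec:rank}

So far, nothing prevents the gradients of all the coordinates of $\Phi_n$ from lying asymptotically in a field of lines or planes. We now exclude this.

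\begin{thm}\label{rank}
The matrix $\Gamma=(\Gamma^{ik})$ has rank three $\mu$-almost everywhere.
\end{thm}

The idea is as follows. If $f$ is harmonic on a flat space of dimension at most two, then $\log(1+|\nabla f|^2)$ is subharmonic. We prove an asymptotic version of this fact for Green's functions at small scales, and find that it contradicts \eqref{green}.

\begin{proof}
The rank is at most three, because this is true of $\Gamma_n$. Suppose that it equals $k\leq2$ on a compact set $E$ of positive measure. After shrinking $E$, we may assume that there are $k$ coordinates whose matrix $\Gamma_u$ of inner products is invertible on $E$, and that $\Gamma_u$, $\gamma$ and $B$ are continuous on $E$. Call these coordinates $u^1,\dots,u^k$. Let $E_n$ be the sets given by Lemma~\ref{sets} for $(\Gamma_u,\gamma,B)$, and fix $K$ with $B_n\leq K$ on $E_n$ for large $n$. We often omit the index $n$.

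\smallskip
\emph{Step 1: the blow-up.} On $E_n$, let $\Pi$ be the projection to the orthogonal complement of $\nabla u^1,\dots,\nabla u^k$. Since $\Gamma$ has rank $k$ on $E$, we have $\Pi\nabla u_n^i\to0$ in $L^1(E_n)$ for every $i$. By \eqref{dense} and the product rule, the same holds for $\Pi\nabla\varphi_{n,j}$. Lemma~\ref{tail} and Corollary~\ref{test} then show that, for each profile $\chi$,
\begin{equation}\label{visible}
\sup_{x\in N_n}\|\Pi\nabla\chi(\tG_x)\|_{L^1(E_n)}\to0.
\end{equation}

For points $x_n\in E_n$ and scales $r_n\to0$, to be chosen presently, we work in the metric $r_n^{-2}\tg_n$. Its Green's function is $f=r_n\tG_{x_n}$. The estimates \eqref{band} and the volume bound in \eqref{green} are invariant under this scaling. Let $\Omega$ denote any set $\{1/L<f<L\}$ with $L$ independent of $n$. Then
\begin{equation}\label{omega}
\int_\Omega\Big(1+|\nabla f|^3+\frac{|\nabla^2f|^2}{|\nabla f|}\Big)\leq C(L,\Lambda).
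\end{equation}
In the rest of this proof, convergence in measure refers to the rescaled volume on each $\Omega$.

By \eqref{visible}, we can let $r_n\to0$ so slowly that $1_{E_n}\Pi\nabla f\to0$ in measure for every choice of $x_n$. Let $e_1,\dots,e_k$ be constant linear combinations of $\nabla u^1,\dots,\nabla u^k$ that are orthonormal at $x_n$, and let $a=a_n^K$. The $e_i$ are uniformly bounded on $\{a>0\}$. We can choose $x_n\in E_n$ such that, for every $\Omega$,
\begin{gather}
\vol(\Omega\setminus E_n)\to0,\qquad\langle e_i,e_l\rangle\to\delta_{il}\text{ in measure},\label{frame1}\\
\int_\Omega\big(|\nabla a|^2+1_{\{a>0\}}|\nabla e_i|^2\big)\to0.\label{frame2}
\end{gather}
Indeed, \eqref{frame1} holds on average over $x_n\in E_n$, by Lemma~\ref{leb}(b) applied to $1_{E_n}$ and to $1_{E_n}\langle\nabla u^i,\nabla u^l\rangle_{\tg}$. The average of the integral in \eqref{frame2} is $O(r_n^2)$, by Fubini's theorem and \eqref{green}.

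Multiply $a$ by $\eta(\delta_n^{-1}\sum|\langle e_i,e_l\rangle-\delta_{il}|)$, where $\delta_n\to0$ slowly. Then \eqref{frame2} persists, $a\to1$ in measure, and $\langle e_i,e_l\rangle\to\delta_{il}$ uniformly on $\{a>0\}$. If $k=2$, we add the field $e_3=e_1\times e_2$, which has the same properties. Put $h_i=\langle\nabla f,e_i\rangle$ and $h=(h_i)$. Our choice of $r_n$ gives
\begin{equation}\label{lost}
\nabla f-\sum_{i\leq k}h_ie_i\to0\quad\text{in measure.}
\end{equation}

\smallskip
\emph{Step 2: removing concentration.} For $S$ a power of $2$, put $\psi=a\,\eta(|\nabla f|/S)$. We write $o(1)$ for a quantity that tends to zero when first $n\to\infty$ and then $S\to\infty$. For fixed $S$, on $\Omega\cap\{\psi>0\}$, the field $\nabla f$ is bounded, $\nabla^2f$ and $\nabla\psi$ are bounded in $L^2$, and
\begin{equation}\label{dh}
\nabla h_i-\nabla^2f(e_i)\to0\quad\text{in }L^2.
\end{equation}
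We claim that, along a subsequence,
\begin{equation}\label{cut}
\int_\Omega|\nabla\psi|\big(1+|\nabla f|^2+|\nabla^2f|\big)=o(1).
\end{equation}
The contribution of $\nabla a$ tends to zero by \eqref{frame2}. The rest is at most a constant times the part of the integral \eqref{omega} over $\{S<|\nabla f|<2S\}$. Along a subsequence, these parts converge for every $S$ and every integer $L$. Their limits are summable in $S$, which proves \eqref{cut}.

By \eqref{omega}, the functions $|\nabla f|^2\log(1+|\nabla f|^2)$ are uniformly integrable on $\Omega$. We may assume that there is a Radon measure $\nu$ on $(0,\infty)$ such that, for all $\chi\in C_c(0,\infty)$,
\[
\int\chi\,d\nu=\lim_n\int\chi(f)|\nabla f|^2\log(1+|\nabla f|^2).
\]
Inserting $\psi$ in the integral changes it only by $o(1)$. We show next that $\nu$ is a convex function. If $k=0$, then $\nu=0$ by \eqref{lost}. For the other cases, fix $0\leq\chi\in C_c^\infty(0,\infty)$.

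\smallskip
\emph{Step 3: the case $k=1$.} Let $\Psi(s)=s\log(1+s^2)$ and
\[
V=\Psi'(h_1)(\nabla f-h_1e_1)+\Psi(h_1)e_1.
\]
Since $f$ is harmonic,
\[
\dv V=\Psi''(h_1)\langle\nabla h_1,\nabla f-h_1e_1\rangle+\big(\Psi(h_1)-h_1\Psi'(h_1)\big)\dv e_1.
\]
By \eqref{frame2} and \eqref{lost}, this tends to zero in $L^1(\Omega\cap\{\psi>0\})$. Integrating $\dv(\psi\chi(f)V)$ and using \eqref{cut}, we get $\int\psi\chi'(f)\langle V,\nabla f\rangle=o(1)$. By \eqref{lost}, this says that $\int\chi'\,d\nu=0$. So $\nu$ is constant.

\smallskip
\emph{Step 4: the case $k=2$.} The field
\[
W_i=\operatorname{curl}(\nabla f\times e_i)=\nabla^2f(e_i)-\nabla_{\nabla f}e_i+(\dv e_i)\nabla f
\]
is divergence free, and $|W_i-\nabla h_i|\leq C|\nabla e_i||\nabla f|$. Pair it with $\nabla(\psi\chi(f)\zeta(h))$, where $\zeta$ is a bounded smooth function on $\R^3$. By \eqref{frame2} and \eqref{cut},
\begin{equation}\label{harm}
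\int\psi\big\langle\nabla h_i,\nabla\big(\chi(f)\zeta(h)\big)\big\rangle=o(1).
\end{equation}
Take $i=3$ and $\zeta=\arctan h_3$. Since $h_3\to0$ in measure by \eqref{lost}, we find
\begin{equation}\label{h3}
\int\psi\chi(f)\frac{|\nabla h_3|^2}{1+h_3^2}=-\int\psi\chi'(f)\arctan(h_3)\langle\nabla h_3,\nabla f\rangle+o(1)=o(1).
\end{equation}

Now let $H(h)=\log(1+|h|^2)$. Its first derivatives $H_i$ are bounded, and
\[
|H_{il}|\leq\frac C{1+|h|^2},\qquad H_{11}+H_{22}=\frac{4(1+h_3^2)}{(1+|h|^2)^2}\geq0.
\]
The Hessian of $f$ is symmetric and trace free, and the square of a symmetric trace free $2\times2$ matrix is a nonnegative multiple of the identity. By \eqref{dh}, the matrix $(\langle\nabla h_i,\nabla h_l\rangle)$ is therefore a nonnegative multiple of $\operatorname{diag}(1,1,0)$, up to two errors. One is bounded by $C|\nabla^2f||\nabla h_3|$, and the other tends to zero in $L^1(\Omega\cap\{\psi>0\})$. Hence
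\[
\int\psi\chi(f)\sum_{i,l}H_{il}\langle\nabla h_i,\nabla h_l\rangle\geq-C\int\psi\chi(f)\frac{|\nabla^2f||\nabla h_3|}{1+|h|^2}+o(1)=o(1).
\]
The last equality follows from Cauchy--Schwarz, \eqref{omega} and \eqref{h3}, since $|h|$ is comparable to $|\nabla f|$ on $\{\psi>0\}$.

Summing \eqref{harm} over $i$ with $\zeta=H_i$, we now obtain $\int\psi\chi'(f)\langle\nabla H(h),\nabla f\rangle\leq o(1)$. An integration by parts and \eqref{cut} give $\int\psi\chi''(f)H(h)|\nabla f|^2\geq o(1)$. Thus $\int\chi''\,d\nu\geq0$, and $\nu$ is convex.

\smallskip
\emph{Step 5: the contradiction.} The set $A_t=\{t<f<2t\}$ satisfies
\[
\vol(A_t)\leq Ct^{-3},\qquad\int_{A_t}|\nabla f|^2=t,\qquad\int_{A_t}|\nabla f|^3\leq Ct^3.
\]
By Jensen's inequality, the mean of $\nu$ on $[t,2t]$ is at most $2\log(1+Ct^2)$. For every $R$, the set $A_t\cap\{|\nabla f|\leq R\}$ carries energy at most $CR^2t^{-3}$. So the same mean is at least $(1-CR^2t^{-4})\log(1+R^2)$. Thus $\nu$ is unbounded as $t\to\infty$ but grows sublinearly. This is impossible for a convex function.
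\end{proof}

\section{Proof of the main results}\label{sec:proof}

We first construct the limit cycle, allowing for a multiplicity.

\begin{prop}\label{cycle}
Along a subsequence there are open sets $M_n'$, with $\vol(M_n\setminus M_n')\to0$ and $\operatorname{Area}(\partial M_n')\to0$, such that $T_n=\Phi_{n\#}\cur{M_n'}$ is a bounded sequence converging weakly to an integral cycle $T$, and $\mathbf M(T_n)\to\mathbf M(T)$. Let $X$ and $\theta$ be as in \eqref{rep}. Then $X$ carries a measurable Riemannian metric $g$ such that $\mu=\theta\vol_g$ and $|dF|_g^2=\sum\Gamma^{ik}\partial_iF\,\partial_kF$ for all cylinder functions $F$.
\end{prop}

\begin{proof}
We may assume that $I(K)=\lim_n\int_{N_n}1_{\{B_n\leq K\}}D_n^3$ exists for all integers $K$. Let $I=\sup I(K)\leq1$. Choose $K_n\to\infty$ so slowly that the integrals of $D_n^3$ over $\{B_n\leq K_n\}$ and over $\{B_n\leq2K_n\}$ both tend to $I$. Put $R_n=\{K_n<B_n\leq2K_n\}$, so that $\delta_n:=\int_{N_n}1_{R_n}D_n^3\to0$. By H\"older's inequality, \eqref{D}, \eqref{res} and Corollary~\ref{test},
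\[
\int_{N_n}1_{R_n}D_n^2|\nabla\log B_n|\leq C(\delta_n^{1/2}+\delta_n^{2/3}),\qquad\int_{M_n}1_{R_n}|\nabla\log B_n|\leq CK_n^{-1/2}.
\]
By the coarea formula, there is $s_n\in(K_n,2K_n)$ such that $M_n'=\{B_n<s_n\}$ has finite perimeter, $\mathbf M(\partial T_n)\to0$, and $\operatorname{Area}(\partial M_n')\to0$.

Let $J_n$ and $J$ be the maps to $\bigwedge^3\ell^2$ with components $J_n^{ikl}$ (for $i,k,l\leq n$) and $J^{ikl}$. By \eqref{norm}, $J_n\to J$ in measure. Since $|J_n|\,d\vol_{g_n}\leq D_n^3\,d\vol_{\tg_n}$, the choice of $K_n$ makes $1_{M_n'}J_n$ uniformly integrable. Therefore $\limsup\mathbf M(T_n)\leq\int|J|\,d\mu$. By Section~\ref{sec:cur}, a subsequence of $(T_n)$ converges to an integral cycle $T$, and $T(F,z_i,z_k,z_l)=\int FJ^{ikl}\,d\mu$. Comparing with \eqref{rep}, we get
\[
J\,\mu=\theta\,\tau\,\hm^3|_X.
\]
In particular $\mathbf M(T)=\int|J|\,d\mu$, and the masses converge by lower semicontinuity.

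Almost everywhere, $\Gamma$ is a nonnegative trace class operator on $\ell^2$ with $\bigwedge^3\Gamma=J\otimes J$, since the corresponding identity holds on $M_n$. By Theorem~\ref{rank}, $J\neq0$. So $\mu$ is concentrated on $X$, and the range of $\Gamma$ is the tangent space of $X$. Let $g$ be the inverse of $\Gamma$ on this space. Then $\vol_g=|J|^{-1}\hm^3|_X$, and both formulas follow.
\end{proof}

To show that $\theta=1$, and to prove Theorem~\ref{weyl}, we work in charts. Since $X$ is rectifiable, \cite[3.2.2]{F} and Lusin's theorem show that it is covered, up to a null set, by countably many disjoint compact sets $E$ of the following kind:
\begin{itemize}
\item some triple $u$ of coordinates is injective on $E$, with Jacobian $J_u>0$;
\item $\theta$ is constant on $E$, and $\mu(E)>0$;
\item $\gamma$, $B$, $J_u$ and the matrix $\Gamma_u$ are continuous on $E$.
\end{itemize}
Fix such a set. Let $E_n$ be given by Lemma~\ref{sets} for these four functions, fix $K$ with $B_n\leq K$ on $E_n$ for large $n$, and put $a=a_n^K$.

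For a smooth map $v:M_n\to\R^3$ and a Lipschitz function $h$, define
\[
v_*h(\xi)=\sum_{v(y)=\xi}h(y)\operatorname{sign}\det dv(y).
\]
The area formula and Stokes' theorem bound its distributional gradient:
\begin{equation}\label{bv}
|\nabla(v_*h)|\leq v_\#\big(|\nabla h||dv|^2\vol\big).
\end{equation}

\begin{lem}\label{chart}
After removing from $E_n$ a set whose volume tends to zero, $u_n|_{E_n}$ is exactly $\theta$-to-one onto its image, and $1_{u_n(E_n)}\to1_{u(E)}$ in $L^1(\R^3)$. Let $\bar h$ denote the mean of $h$ over the fibers of $u_n|_{E_n}$. Then
\begin{equation}\label{fiber}
\|h-\bar h\|_{L^2(E_n)}^2\leq\varepsilon_n\|h\|_{W^{1,2}(M_n)}^2\quad\text{for all $h$,}
\end{equation}
where $\varepsilon_n\to0$. If $\theta=1$, we can take $\varepsilon_n=0$.
\end{lem}

\begin{proof}
Let $\kappa_n(\xi)$ be the number of preimages of $\xi$ in $E_n$. By the area formula, $\kappa_n\to\theta1_{u(E)}$ weakly. For a cylinder function $F$, the functions $u_{n*}(a\,F\circ\Phi_n)$ are bounded in $BV$ by \eqref{bv}. Their $L^1$-distance from $\kappa_n$ is at most a constant times $\|F\circ\Phi_n-1_{E_n}\|_{L^1}$. Taking $F$ close to $1_E$ in $L^1(\mu)$, we see that $(\kappa_n)$ is precompact in $L^1$, and so it converges in $L^1$. As $\kappa_n$ is integer valued, $\int_{\{\kappa_n\neq\theta\}}\kappa_n\to0$. We remove the preimage of $\{\kappa_n\neq\theta\}$.

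By Proposition~\ref{limit}(a), it suffices to show that $\|h_n-\bar h_n\|_{L^2(E_n)}\to0$ when $h_n$ is bounded in $W^{1,2}$ and converges in measure. By approximation we may take $h_n=F\circ\Phi_n$ with $F$ continuous. Since $u$ is injective on the compact set $E$, the oscillation of this function on the fibers tends to zero uniformly.
\end{proof}

Now let $r_n\to0$ be any sequence with $\varepsilon_n/r_n^2\to0$. We use the metric $r_n^{-2}g_n$, and write $m$ for its volume measure. For $x\in E_n$ put
\[
v=\frac{\Gamma_{u,n}(x)^{-1/2}(u_n-u_n(x))}{r_n},\qquad q_s=r_n^3\,p_{sr_n^2}(x,\cdot),\qquad Q=q_1+\int_0^\infty e^{-s}q_s\,ds.
\]
Let $\hat g=r_n^{-2}\gamma_n(x)^{-4}\tg_n$. Its Green's function with pole $x$ is $f=r_n\gamma_n(x)G_x/\gamma_n$. Finally, let $\omega_s(\xi)=(4\pi s)^{-3/2}e^{-|\xi|^2/4s}$.

\begin{lem}\label{blow}
There are sets $E_n'\subset E_n$ with $\vol(E_n\setminus E_n')\to0$ such that the following hold for every sequence of points $x=x_n\in E_n'$.
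\begin{enumerate}
\item[(a)] The density of $v_\#(m|_{E_n})$ is uniformly bounded and converges to $\theta$ in $L^1_{\rm loc}(\R^3)$.
\item[(b)] $\int(1_{M_n\setminus E_n}+|\nabla a|)Q\,dm\to0$, and $\vol_{\hat g}(\{f>t\}\setminus E_n)\to0$ for all $t>0$.
\item[(c)] $v_\#(q_sm)\to\omega_s\,d\xi$ weakly, for all $s>0$.
\item[(d)] Let $h_n$ be Lipschitz, with $0\leq h_n\leq A\min(1,Q)$ and $\int|\nabla h_n|^2dm\leq A$ for a constant $A$. Then there is a function $h\geq0$ with $h^2\in W^{1,1}(\R^3)$ such that, along a subsequence, $\int|h_n-1_{E_n}h\circ v|\,dm\to0$.
\end{enumerate}
\end{lem}

\begin{proof}
For (a)--(c) we show that countably many nonnegative quantities tend to zero on average over $x\in E_n$. Chebyshev's inequality and a diagonal argument then give $E_n'$.

Fix $R>0$. Since $1_{u_n(E_n)}$ converges in $L^1$, the proportion of the ball of radius $Rr_n$ about $u_n(x)$ that lies outside $u_n(E_n)$ tends to zero on average. By the injectivity of $u$ on $E$, the ratios $J_{u,n}/J_{u,n}(x)$ and $\gamma_n/\gamma_n(x)$ tend to $1$ uniformly on $E_n\cap\{|v|\leq R\}$. This gives (a). Part (b) follows from Lemma~\ref{leb} applied to $1_{E_n}$, and from the fact that $\int|\nabla a|Q\,dm$ has average $O(r_n)$.

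For (c), let $\phi(s)=\int e^{i\xi\cdot v}q_s\,dm$. Then $\phi(0)=1$, and the heat equation gives
\[
\big|\phi'(s)+|\xi|^2\phi(s)\big|\leq C_E(1+|\xi|^2)\int\big(r_n|\Delta_{g_n}u_n|+|\Gamma_{u,n}-\Gamma_{u,n}(x)|\big)q_s\,dm,
\]
where $C_E$ is independent of $n$. By Corollary~\ref{test} and Lemma~\ref{leb}(a), the last integral tends to zero on average over $x$ and over bounded intervals of $s$. Hence $\phi(s)\to e^{-s|\xi|^2}$, which proves (c). In particular, the measures $v_\#(Qm)$ are tight.

For (d), let $\rho_n=v_*(ah_n^2)$. By \eqref{bv} and (b), the measure $|\nabla\rho_n|$ is bounded by a constant times $v_\#(h_n|\nabla h_n|m)$, plus a measure whose mass tends to zero. So a subsequence of $\rho_n$ converges in $L^1_{\rm loc}$ to a $BV$ function $\rho$. By Cauchy--Schwarz, (a) and (b), $|\nabla\rho|(O)$ is at most a constant times $|O|^{1/2}$ for every open set $O$. Thus $\rho\in W^{1,1}$.

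By \eqref{fiber}, $\int_{E_n}|h_n-\bar h_n|^2dm=O(\varepsilon_n/r_n^2)\to0$. Regard $\bar h_n$ as a function on $\R^3$ that vanishes outside $v(E_n)$. By (b), $\rho_n-\theta\bar h_n^2\to0$ in $L^1$. Hence $\bar h_n\to h:=(\rho/\theta)^{1/2}$ in $L^1_{\rm loc}$, and (d) follows from (a), (b) and tightness.
\end{proof}

By \eqref{heat} and the spectral theorem, part (d) applies to $q_1$ and to $\int_{1/S}^Sq_s\,ds$ for every $S>1$. By (a) and (c), the limits are $\omega_1/\theta$ and $\theta^{-1}\int_{1/S}^S\omega_s\,ds$. The first of these gives
\begin{equation}\label{diag}
r_n^3\,p_{2r_n^2}(x_n,x_n)=\int q_1^2\,dm\longrightarrow\theta^{-1}(8\pi)^{-3/2}.
\end{equation}
Next, write $r_nG_x=\int_0^\infty e^{-sr_n^2}q_s\,ds$. The part with $s<1/S$ has $L^1(m)$-norm at most $1/S$, and the part with $s>S$ is at most $C(S^{-1/2}+r_n)$. Moreover, $\gamma_n(x)/\gamma_n$ is bounded and tends to $1$ on $E_n\cap\{|v|\leq R\}$. Letting $S\to\infty$, we obtain
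\begin{equation}\label{coulomb}
f-\frac{1_{E_n}}{4\pi\theta|v|}\longrightarrow0\quad\text{in $m$-measure.}
\end{equation}

\begin{prop}\label{one}
The multiplicity $\theta$ equals one.
\end{prop}

\begin{proof}
Choose $r_n$ as above and $x_n\in E_n'$. Fix $L>2$ so large that $4\pi+4C/L<5\pi$, where $C$ is the constant in \eqref{sharp}. By Lemma~\ref{top}, along a subsequence one of finitely many fixed intervals $(L^{3i-1},L^{3i+1})$ is simple for $f$. Denote it by $(t/L,tL)$.

Each component of its preimage meets every level in this interval. So we may assume that the components are $U_1,\dots,U_\beta$, with $\beta\leq\Lambda+1$ independent of $n$. The flux $\vartheta_i$ of $f$ through $U_i$ does not depend on the level, and $\sum\vartheta_i=1$.

Let $\chi$ be smooth, nonnegative, and positive exactly on $(t/L,tL)$. Lemma~\ref{blow}(d) applies to each function $\chi(f)1_{U_i}$. Indeed, its energy is at most a constant times its energy for $\hat g$, which is bounded. On its support $r_nG_x$ is bounded below, and hence so is $Q$. Let $h_i$ be the limits. They have pairwise zero products, and $\sum h_i=\chi(1/(4\pi\theta|\xi|))$ by \eqref{coulomb}. Therefore the indicator of $\{h_i>0\}$ is in $W^{1,1}_{\rm loc}$ on the open annulus where this sum is positive. The annulus is connected, so only one of the $h_i$ is nonzero, say $h_1$.

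Put $A=\{t<f<t'\}$ with $t'=1.01\,t$. By \eqref{coulomb} and Lemma~\ref{blow}(a) and (b), we have $\vol_{\hat g}(A\cap U_i)\to0$ for $i\geq2$, while
\[
\vol_{\hat g}(A)\longrightarrow\theta\cdot\frac{4\pi}3\,\frac{t^{-3}-t'^{-3}}{(4\pi\theta)^3}\leq\frac{t'-t}{(4\pi\theta)^2t^4}.
\]
We now apply \eqref{sharp}. Its last term tends to zero, because the unscaled levels tend to infinity. By H\"older's inequality in the metric $\hat g$, for large $n$,
\[
\vartheta_i(t'-t)=\int_{A\cap U_i}|\nabla f|^2\leq\vol_{\hat g}(A\cap U_i)^{1/3}\big(5\pi t'^2(t'-t)\big)^{2/3}.
\]
Thus $\vartheta_i\to0$ for $i\geq2$, and so $\vartheta_1\to1$. The case $i=1$ then yields $\theta^2\leq(5/4)^2(1.01)^4<4$. Since $\theta$ is a positive integer, $\theta=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Propositions~\ref{cycle} and~\ref{one}, $T=\cur X$ and $\mu=\vol_g$. This proves (i) and (iii). Since $L^2(\mu)$ is infinite dimensional, Proposition~\ref{limit}(a) shows that every $\lambda_j$ is finite. Parts (ii) and (iv) now follow from Proposition~\ref{limit} and the formula for $|dF|_g^2$ in Proposition~\ref{cycle}.
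\end{proof}

\begin{proof}[Proof of Theorem~\ref{weyl}]
Let $M_n\in\cM(\Lambda)$ and $t_n\to0$ be arbitrary, and pass to a subsequence as above. Since $\theta=1$, we have $\varepsilon_n=0$ in every chart, so we may take $r_n=(t_n/2)^{1/2}$. By \eqref{diag}, $(4\pi t_n)^{3/2}p_{t_n}(x,x)\to1$ uniformly on $E_n'$. The sets $E_n'$ of finitely many charts cover all but an arbitrarily small part of the volume, for large $n$. Together with \eqref{heat}, this gives convergence in $L^1(M_n)$. As the sequences were arbitrary, the first assertion follows.

Consequently, the Laplace transforms of the measures $t_n^{3/2}\sum_j\delta_{t_n\lambda_j(M_n)}$ converge to $(4\pi s)^{-3/2}$ for every $s>0$. By the continuity theorem for Laplace transforms, the masses which these measures give to $[0,1]$ converge to $1/(6\pi^2)$. This is the second assertion.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{geom}]
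In case (a), the isoperimetric inequality implies \eqref{sob} by the usual coarea argument. In case (b), the scalar curvature equals the Yamabe constant $Y$, and $Y\|h\|_6^2\leq\int(8|\nabla h|^2+Yh^2)$. The second variation at $h=1$ gives $\lambda_1\geq Y/2$. So \eqref{sob} holds with constant $10/Y$.
\end{proof}

\section{Examples of oscillation and collapse}\label{sec:ex}

We conclude by showing that each bound in the definition of $\cM(\Lambda)$ is needed for Theorem~\ref{weyl}.

\begin{example}
Let $P$ be a closed oriented Riemannian $3$-manifold whose scalar curvature is not identically zero, and suppose that $\pi_1(P)$ surjects onto $\Z^3$. Let $P_n$ be the corresponding cover with deck group $(\Z/n)^3$. The inequality \eqref{sob} is scale invariant. It holds uniformly on the $P_n$, by the local Sobolev inequality and the discrete one on $(\Z/n)^3$. Uniformly in $n$ we have
\[
(4\pi s)^{3/2}p_s(x,x)=1+\tfrac s6\Scal(x)+O(s^2)\quad\text{on }P_n.
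\]
Hence, once the $P_n$ are rescaled to volume one, the first assertion of Theorem~\ref{weyl} fails at times of order $n^{-2}$.

If $P$ is a torus, the only missing hypothesis is the bound on scalar curvature. If $P$ is the connected sum of three copies of $S^1\times S^2$, with a metric of positive scalar curvature, the only missing hypothesis is the bound on $b_1$.
\end{example}

\begin{example}
Consider the product of a round $2$-sphere of radius $1/n$ with a circle of length $n^2/(4\pi)$. It has volume one, positive scalar curvature and $b_1=1$. At time $t=1/n$ we have $(4\pi t)^{3/2}p_t(x,x)\geq n$. So the Sobolev inequality cannot be omitted either.
\end{example}

\end{document}
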